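\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\E{\mathbb E}\def\P{\mathbb P}\def\B{\mathbb B}
\def\F{\mathscr F}\def\CM{\mathscr H}\def\En{\mathcal E}
\def\d{\mathrm d}\def\e{\mathrm e}\def\vv{\varepsilon}\def\gg{\gamma}
\def\nn{\nabla}\def\ll{\lambda}\def\LL{\Lambda}\def\aa{\alpha}
\def\Lip{\operatorname{Lip}}

\title{\bf Coalescence of Minimizers and Gradient Estimates for Inviscid Stochastic Hamilton--Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Gradient estimates are proved for the Markov semigroup of a first order stochastic Hamilton--Jacobi equation on a torus of any dimension. The Hamiltonian is uniformly convex, there is no viscosity, and the noise is a homogeneous trace class Wiener process whose gradient has spatial regularity $\aa$. For $\aa\in(0,1)$, the semigroup maps bounded measurable functions to Lipschitz functions, all solutions become equal after a finite random time, and their laws converge exponentially in total variation. The reason is that the action minimizers merge into finitely many curves. For $\aa>1$ all these assertions are false. The results apply to the inviscid Burgers equation and to convex scalar conservation laws on the circle.
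\end{abstract}

\section{Introduction}

Two basic questions about a dissipative SPDE are whether its Markov semigroup regularizes measurable functions, and whether it converges in total variation. For non-linear monotone equations with trace class noise, F.-Y. Wang studied them by Harnack inequalities in \cite{W07} and by asymptotic couplings by reflection in \cite{W15}. The latter paper contains the first gradient estimates for stochastic porous media and $p$-Laplacian equations. In both papers the drift must dissipate the difference of two solutions in the Cameron--Martin norm of the noise. They therefore rest on a diffusion term, which may degenerate, but not too much.

We ask whether a diffusion term is needed at all. The model is
\begin{equation}\label{HJ}
\d X_t+H(\nn X_t)\,\d t=\d W_t\quad\text{on }\T^d:=\R^d/(2\pi\Z)^d .
\end{equation}
It is monotone in the sense that its solution map preserves order and does not increase uniform distances. For $H(p)=\frac12|p|^2$, the field $\nn X_t$ solves the inviscid stochastic Burgers equation.

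The ergodic theory of \eqref{HJ} was started by E, Khanin, Mazel and Sinai \cite{EKMS} for $d=1$. See \cite{IK,DS} for higher dimensions and \cite{DV} for scalar conservation laws. For smooth forcing, exponential convergence in weak metrics or along trajectories is proved in \cite{Bor} for $d=1$ and in \cite{IKZ} for kick forcing in any dimension. To our knowledge, neither the strong Feller property nor convergence in total variation has been proved for \eqref{HJ} with Gaussian noise. There are two obstacles.
\begin{enumerate}
\item[(i)] Because of shocks, the difference of two solutions is in general not $C^1$, whereas the Cameron--Martin directions are. So one can neither reflect the noise along this difference nor use it as a Girsanov drift.
\item[(ii)] Solutions are described by action minimizing paths. These paths anticipate the noise, and for $d\ge2$ they are not ordered.
\end{enumerate}

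We show that a rough force makes the minimizers merge into finitely many curves. The solution then depends on its initial value only through finitely many numbers, and a finite-dimensional shift of the noise can match these numbers for two initial values. Our assumptions, for a fixed $\aa>0$, are the following.
\begin{enumerate}
\item[$(A1)$] (Convexity) $H\in C^3(\R^d)$ has bounded second and third derivatives, and $\nn^2H\ge cI$ for some $c>0$.
\item[$(A2)$] (Noise) $W$ is a centered Gaussian field with $\E W_s(x)W_t(y)=(s\wedge t)R(x-y)$, where
$$R(x)=\sum_{k\in\Z^d}q_k^2\cos(k\cdot x),\qquad q_k=q_{-k}\asymp(1+|k|)^{-\frac d2-1-\aa}.$$
\end{enumerate}
Here $\asymp$ means that the ratio lies between two positive constants. Both $W$ and the force $\nn W$ are trace class in $L^2$, and $\nn W_t\in C^{\aa'}$ for all $\aa'<\aa$. We realize $W$ as the coordinate process on $\Omega=\{W\in C([0,\infty);C^1(\T^d)):W_0=0\}$, with law $\P$ and filtration $(\F_t)$.

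A \emph{path} is an absolutely continuous curve in $\T^d$ with square integrable derivative. We use the same letter for a lift to $\R^d$. On $\T^d$, $|x-y|$ denotes the distance. Let $L$ be the Legendre transform of $H$. The \emph{action} of a path on $I=[a,b]$ is
$$S_I^W(\gg)=\int_a^bL(\dot\gg_t)\,\d t+\int_a^bW(\d t,\gg_t),\qquad
\int_a^bW(\d t,\gg_t):=[W_t(\gg_t)]_a^b-\int_a^b\nn W_t(\gg_t)\cdot\dot\gg_t\,\d t.$$
It depends only on the increments of $W$ in $I$. A \emph{minimizer on $I$} is a path of least action among the paths with the same endpoints. As usual (see \cite{EKMS,IK}), the solution of \eqref{HJ} with initial value $h\in C(\T^d)$ is defined by the Lax--Oleinik formula
$$X_t(h)(y)=X^W_t(h)(y)=\min\big\{h(\gg_0)+S^W_{[0,t]}(\gg):\ \gg_t=y\big\}.$$
It is the uniform limit of the viscosity solutions for mollified noise. Since $X_t(h+c)=X_t(h)+c$, we take as state space $\B=C(\T^d)/\R$, with the norm $\|h\|=\max h-\min h$. Let
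$$P_tf(h)=\E f(X_t(h)),\qquad f\in\mathscr B_b(\B),$$
and let $P_t(h,\cdot)$ be the law of $X_t(h)$ in $\B$.

Section 2 states the results and compares them with earlier work. Section 3 controls the noise near a minimizer on small scales, and Section 4 proves coalescence. Sections 5 and 6 prove the assertions on $P_t$ for $\aa<1$ and $\aa>1$ respectively. Section 7 treats specific models.

\section{Main results}

We assume $(A1)$ and $(A2)$ throughout. The dimension $d\ge1$ is arbitrary.

\subsection{For $\aa\in(0,1)$}

\begin{thm}\label{T1}
Let $\aa\in(0,1)$. There exist constants $C,\kappa>0$ such that for all $t>0$, $f\in\mathscr B_b(\B)$ and $h,h'\in\B$,
$$|P_tf(h)-P_tf(h')|\le\exp\Big[C\Big(\log\frac2{t\wedge1}\Big)^{1/\kappa}\Big]\,\|f\|_\infty\|h-h'\|.$$
In particular, $P_t$ is strong Feller for every $t>0$.
\end{thm}

\begin{thm}\label{T2}
Let $\aa\in(0,1)$. There exist constants $C,\ll>0$ with the following properties.
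\begin{enumerate}
\item[$(1)$] There is a random time $\tau_*$ with $\P(\tau_*>t)\le C\e^{-\ll t}$ such that, almost surely,
$$X_t(h)=X_t(h')\ \text{ in }\B\qquad\text{for all }t\ge\tau_*\text{ and all }h,h'\in\B.$$
\item[$(2)$] $P_t$ has a unique invariant probability measure $\mu$, and
$$\sup_{h\in\B}\|P_t(h,\cdot)-\mu\|_{var}\le C\e^{-\ll t},\qquad t\ge0.$$
\end{enumerate}
\end{thm}

\paragraph{Remark 2.1.} (1) Theorem \ref{T1} and Theorem \ref{T2}(2) are the counterparts of \cite[Theorems 2.1(1) and 2.2(1)]{W15} for an equation with no diffusion. They do not contain those results. Our short time bound is not polynomial, and we do not claim that it is optimal.

(2) In \cite{Bor,IKZ} two solutions approach each other exponentially. In Theorem \ref{T2}(1) they become equal, although they are driven by the same noise.

\medskip
Both theorems come from the following property of minimizers.

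\begin{thm}\label{T3}
Let $\aa\in(0,1)$. Almost surely, for all $0\le s<a<b<t$, the minimizers on $[s,t]$, with arbitrary endpoints, have only finitely many distinct restrictions to $[a,b]$. Consequently, for each $t>0$ there are finitely many random points $z_i\in\T^d$ and random functions $g_i\in C(\T^d)$ such that
$$X_t(h)=\min_i\big\{X_{t/2}(h)(z_i)+g_i\big\}\qquad\text{for all }h\in C(\T^d).$$
\end{thm}

\paragraph{Remark 2.2.} (1) For the Burgers equation, exact coalescence is known when the forcing is carried by Poisson points \cite{BCK}. For continuous forcing the known results give exponential approach; see \cite{Bak} and the references there. Exact coalescence is also known in planar models such as Liouville quantum gravity \cite{GM} and the directed landscape \cite{BGH}, where the proofs use planarity.

(2) Several ideas below come from elsewhere. Local modification of the environment along a geodesic, combined with a counting argument, goes back to van den Berg and Kesten \cite{BK}. Dembin, Elboim and Peled \cite{DEP1} perturbed the environment to show that lattice geodesics which stay close must meet. In a continuum one has to pass through infinitely many scales, and this is the work of Sections 3 and 4. The scaling \eqref{scale} is the usual balance of kinetic and potential energy, which \cite{DEP2} establishes for a related model. The form of inequality \eqref{ASF} is taken from \cite{HM}, anticipating shifts were used for the strong Feller property in \cite{HM2}, and the iteration over shrinking time intervals follows \cite{LR}.

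\subsection{For $\aa>1$}

\begin{thm}\label{T4}
Let $\aa>1$. There is a Lipschitz function $g$ on $\T^d$ such that $P_t(0,\cdot)$ and $P_t(\delta g,\cdot)$ are mutually singular for all $t>0$ and $\delta>0$.
\end{thm}

\paragraph{Remark 2.3.} Thus Theorems \ref{T1} and \ref{T2} fail for $\aa>1$, although every Fourier mode is forced. The proof shows that Theorem \ref{T3} fails too. We do not settle the case $\aa=1$. The threshold can be read off from \eqref{scale}: two minimizers at distance $\vv$ interact in time $\vv^{2(1-\aa)/3}$, and these times are summable over dyadic $\vv\le1$ exactly when $\aa<1$.

\section{Regularity of minimizers}

In Sections 3--5 we let $\aa\in(0,1)$ and $T\in(0,1]$. Constants $C,c>0$ may change from line to line and do not depend on $T$. An integer $j$ is called \emph{large} if $j\ge C\log(2/T)$ for a sufficiently large $C$. The events below are built from analytic sets, and we use completed $\sigma$-fields.

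\subsection{Elementary facts}

The Cameron--Martin space $\CM$ consists of the functions $F_t=\int_0^tf_r\,\d r$ with $f\in L^2(\d r;\mathbb H^{d/2+1+\aa})$, where $\mathbb H^\sigma$ is the Sobolev space on $\T^d$. The norms of $F$ and $f$ are equivalent. We have $S_I^{W+F}(\gg)=S_I^W(\gg)+\int_If_t(\gg_t)\,\d t$. We drop the indices of $S$ when they are clear.

\medskip\noindent{\bf (a)} The noise term of the action is continuous under weak convergence of paths. So minimizers exist, and a minimizing sequence converges weakly to the minimizer when this is unique. Let
$$K=C\Big(T^{-1/2}+\sup_{t\le1}\|\nn W_t\|_\infty\Big),\qquad\text{so that}\quad\P(K>u)\le C\e^{-cTu^2}.$$
By comparison with a segment, every minimizer on $[0,T]$ satisfies $\int_0^T|\dot\gg|^2\le K^2$. Its length on an interval $I$ is thus at most $K|I|^{1/2}$.

\medskip\noindent{\bf (b)} Let $\gg$ be a minimizer on $[0,T]\supset[a,a+\rho]$, and let $|x-\gg_a|\le\rho$. The segment from $(a,x)$ to $(a+\rho,\gg_{a+\rho})$, in the nearby lift, has action at most $S_{[a,a+\rho]}(\gg)+CK^2\sqrt\rho$. This follows from (a), Jensen's inequality and $|\nn L(w)|\le C(1+|w|)$. The same holds with time reversed. Hence the minimal action $A(x,y)$ on $[0,T]$ satisfies
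\begin{equation}\label{Hol}
|A(x,y)-A(x',y')|\le CK^2\sqrt\rho\qquad\text{if }|x-x'|,|y-y'|\le\rho\le T/2.
\end{equation}

\medskip\noindent{\bf (c)} For fixed $x,y$ the minimizer is a.s.\ unique. Indeed, for $F\in\CM$ the function $\ll\mapsto A^{W+\ll F}(x,y)$ is concave. By Fubini's theorem and the Cameron--Martin theorem it is a.s.\ differentiable at $0$. Then $\int f_t(\gg_t)\,\d t$ is the same for all minimizers, and countably many $f$ separate paths.

\medskip\noindent{\bf (d)} Let $0\ne F\in\CM$, and let $E$ be an event such that $\{\ll:W+\ll F\in E\}$ has diameter at most $\delta$ for every $W$. Conditioning on the part of $W$ orthogonal to $F$ gives $\P(E)\le\delta\|F\|_\CM$.

\subsection{Reference curves}

Put
$$\zeta=\frac3{2(1-\aa)}>\frac32,\qquad\beta=\frac{3+\aa}2\in(1+\aa,2),\qquad\nu=\frac1{2-\beta}>2.$$
To an interval $I$ with $|I|\le1$ we attach a length, an energy and a norm:
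\begin{equation}\label{scale}
\vv_I=|I|^\zeta,\qquad\En_I=\frac{\vv_I^2}{|I|}=|I|^{1/2}\vv_I^{1+\aa},\qquad
\|Y\|_I=\frac{\sup_I|Y|}{\vv_I}+\frac{\|\dot Y\|_{L^2(I)}}{\En_I^{1/2}}.
\end{equation}
Let $I_k(s)$ be the interval of length $3^{-k}$ centered at $s$, and let $\En_k=3^{-(2\zeta-1)k}$ be its energy. If $I'$ is one of the three thirds of $I$, then $\|Y\|_{I'}\le3^\zeta\|Y\|_I$.

We call a path $\gg$ \emph{$\LL$-regular on $I$} (for $W$) if there is a continuous $p:I\to\R^d$ such that
\begin{equation}\label{reg}
-\LL\En_I\le S_{[a,b]}(\gg+Z)-S_{[a,b]}(\gg)-[p\cdot Z]_a^b\le C_*\int_a^b|\dot Z|^2+\LL\En_I
\end{equation}
for all $[a,b]\subset I$ and all $\R^d$-valued paths $Z$ on $[a,b]$ with $|Z_a|\le\vv_I$. Here $C_*$ is a sufficiently large constant depending only on $H$. Such a path is $C\LL$-regular on each third of $I$.

Since minimizers are not adapted, we approximate them by \emph{reference curves}, by which we mean adapted $\R^d$-valued processes with $C^1$ trajectories.

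\begin{lem}\label{L1}
Let $\theta$ be a reference curve on $I=[s,s+\tau]$, $\tau\le1$, and let $\vv=\vv_I$. Put
$$G(t,y)=\int_s^tW(\d r,\theta_r+y),\qquad\theta^{x,v}_t=x+\int_s^t\nn H\big(v+\nn G(r,0)\big)\,\d r.$$
There is an $\F_{s+\tau}$-measurable $M\ge1$, independent of $\F_s$, with $\P(M>u)\le C\e^{-cu^2}$, such that a.s.\ the following holds for every minimizer $\gg$ on $I$, with $D:=1+\|\gg-\theta\|_I$.
\begin{enumerate}
\item[$(1)$] $\gg$ is $C(D+M^\nu)^2$-regular on $I$.
\item[$(2)$] $3^\zeta(1+\|\gg-\theta^{x,v}\|_I)\le\frac12D+CM^\nu$ for some $(x,v)\in\vv\Z^d\times\frac\vv\tau\Z^d$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\En=\En_I$. Since $\theta$ is adapted and of finite variation, $G$ is an It\^o integral. It rotates each pair of Fourier coefficients of $\d W$ by an adapted angle. By L\'evy's theorem, $G$ has the law of $(W_t-W_s)_{t\in I}$ and is independent of $\F_s$. Let
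$$M=1+\frac\tau\vv\sup_{t\in I,\,y\in\R^d}\frac{|\nn G(t,y)-\nn G(t,0)|}{(1+|y|/\vv)^{\beta-1}}.$$
By $(A2)$, $\E|\nn W_1(y)-\nn W_1(y')|^2\le C|y-y'|^{2\aa}$. By Dudley's and Borell's inequalities, the supremum of the numerator over $t\in I$, $|y|\le2^i\vv$ has sub-Gaussian norm at most $C\tau^{1/2}(2^i\vv)^\aa=C2^{i\aa}\vv/\tau$. As $\beta-1>\aa$, summing over $i\ge0$ gives the tail bound for $M$.

For any path $Y$ on $[a,b]\subset I$ we have $\int_a^bW(\d t,\theta_t+Y_t)=\int_a^bG(\d t,Y_t)$. This is clear for spatially smooth $W$, and follows in general by mollifying $W$ and $G$ in space. For $\tilde G(t,y)=G(t,y)-G(t,0)-\nn G(t,0)\cdot y$, the definition of $M$ gives
$$\Big|\int_a^b\tilde G(\d t,Y_t)\Big|\le3M\En(1+\|Y\|)^\beta,$$
where $\|\cdot\|$ is the norm $\|\cdot\|_I$ restricted to $[a,b]$. Fix $v$ and put $p_t=v+\nn G(t,0)$. Then every path $\eta$ on $[a,b]$ satisfies
\begin{equation}\label{exp}
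S_{[a,b]}(\eta)=\int_a^b\mathscr L(\dot\eta,p)\,\d t+[p\cdot\eta]_a^b+c_{a,b}+r(\eta),\qquad|r(\eta)|\le3M\En(1+\|\eta-\theta\|)^\beta.
\end{equation}
Here $c_{a,b}$ does not depend on $\eta$, and by $(A1)$,
$$\mathscr L(w,p):=L(w)-p\cdot w+H(p)\asymp|w-\nn H(p)|^2.$$

The map $v\mapsto\int_I\nn H(v+\nn G(r,0))\,\d r$ is the gradient of a uniformly convex function, hence bijective. Choose $(x,v)$ so that $\theta^{x,v}$ has the same endpoints as $\gg$, and let $u=\En^{-1/2}\|\dot\gg-\dot\theta^{x,v}\|_{L^2(I)}$. Then $\|\gg-\theta^{x,v}\|_I\le2u$. Since $S(\gg)\le S(\theta^{x,v})$, \eqref{exp} gives $u^2\le CM(D+2u)^\beta$. By Young's inequality, for every $\delta>0$,
$$u\le\delta D+C_\delta M^\nu.$$
Rounding $(x,v)$ to the lattice changes $\theta^{x,v}$ by at most $C$ in $\|\cdot\|_I$. Taking $\delta$ small proves (2).

For (1), keep the unrounded $v$. Let $Z$ be as in \eqref{reg} and $z=\En^{-1/2}\|\dot Z\|_{L^2}$. By \eqref{exp}, the middle term of \eqref{reg} lies between $\En(cz^2-Cu^2)$ and $C\En(z^2+u^2)$, up to an error of at most $6M\En(D+1+2z)^\beta$. Young's inequality now gives (1).
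\end{proof}

We iterate this lemma over scales, as in Campanato's method, and count the reference curves that are used.

\begin{lem}\label{L2}
There is $m_0$ with the following property. Let $m\ge m_0$, and let $\theta$ be a reference curve on $I_k(s)=[a,b]$, $k\ge0$. There are an event $E\in\F_b$ with $\P(E\,|\,\F_a)\ge1-\e^{-m^2}$, and lists $\Theta_i$ of at most $\e^{Cm^2}$ reference curves on $I_{k+i}(s)$, such that the following holds on $E$ for $m\le i\le2m$. Every minimizer $\gg$ on $I_k(s)$ with $\|\gg-\theta\|_{I_k(s)}\le2^m$ is $m^{3\nu}$-regular on $I_{k+i}(s)$, and $\|\gg-\vartheta\|_{I_{k+i}(s)}\le m^{3\nu}$ for some $\vartheta\in\Theta_i$.
\end{lem}

\begin{proof}
Let $\Theta_0=\{\theta\}$. Given $\vartheta\in\Theta_i$ and $I=I_{k+i}(s)$, call a lattice pair $(x,v)$ of Lemma \ref{L1} admissible if $|\vartheta^{x,v}-\vartheta|\le4^m\vv_I$ on the left third of $I$. Use this condition at the two ends of the left third. By the strong monotonicity of $\nn H$, at most $C4^{2dm}$ pairs are admissible. The set of admissible pairs is known when the middle third begins. So we can enumerate the corresponding $\vartheta^{x,v}$ as reference curves on the middle third $I_{k+i+1}(s)$, padding the list with zero curves to a deterministic length. Doing this for all $\vartheta\in\Theta_i$ defines $\Theta_{i+1}$.

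The lists with $i\le2m$ have at most $\e^{Cm^2}$ members in total. Let $E$ be the event that $M\le C'm$ for all of them, where $C'$ is so large that $\P(E\,|\,\F_a)\ge1-\e^{-m^2}$. On $E$, Lemma \ref{L1}(2) successively provides $\vartheta_i\in\Theta_i$ such that $D_i=1+\|\gg-\vartheta_i\|_{I_{k+i}(s)}$ satisfies
$$D_{i+1}\le\tfrac12D_i+Cm^\nu,\qquad\text{hence}\quad D_i\le2^{m+1-i}+Cm^\nu.$$
Each chosen pair is admissible, because $\frac32D_i+Cm^\nu\le4^m$ for $m\ge m_0$. For $i\ge m$ we have $D_i\le Cm^\nu$, and Lemma \ref{L1}(1) completes the proof.
\end{proof}

Set
$$\kappa=\frac1{40\nu},\qquad n_j=\lceil j^\kappa\rceil,\qquad\LL_j=j^{1/10}.$$
With $n=n_j$, a \emph{site of level $j$} is an interval $V=I_{j-2n-1}(s)$. Its \emph{windows} are the two outer thirds of each interval $I_k(s)$, $j-2n\le k\le j+n$. Its \emph{flanks} are the two intervals of length $3^{-(j-n)}$ at the ends of $V$. The windows and flanks do not overlap.

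The modification in Section 4 has a cost that is exponential in a power of the regularity constant. We therefore need many sites where this constant is only a small power of $j$.

\begin{lem}\label{L3}
Let $j$ be large, and let $U\subset[T/8,7T/8]$ be an interval of length $3^{-j/2}$. Then $U$ contains a deterministic family of non-overlapping sites of level $j$ such that, outside an event of probability at most $\e^{-cj^2}$, every minimizer on $[0,T]$ is
\begin{enumerate}
\item[$(1)$] $j^{3\nu}$-regular on the flanks of all these sites, and
\item[$(2)$] $\LL_j$-regular on all windows of at least $3^{j/4}$ of them.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k_0$ be the least integer with $3^{-k_0}\le T/4$, let $s\in[T/8,7T/8]$, and let $k$ be large. If $K\le2^{k/4}$, each minimizer on $[0,T]$ has a lift with $\|\gg\|_{I_{k_0}(s)}\le CK3^{\zeta k_0}\le2^{k-k_0}$. Apply Lemma \ref{L2} on $I_{k_0}(s)$ with $\theta=0$ and $m=k-k_0$. We obtain a list of at most $\e^{Ck^2}$ reference curves on $I_k(s)$. Outside an event of probability $\e^{-ck^2}$, every minimizer on $[0,T]$ is $k^{3\nu}$-regular on $I_k(s)$ and has a lift within $k^{3\nu}$ of a listed curve. Taking $k=j-n$, where $n=n_j$, and a union bound over at most $2\cdot3^j$ flanks, we get (1) for any non-overlapping family of sites.

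For (2), fix an integer $C_1\ge3$ with $2^{C_1}>3^\zeta$, and put $m=C_1n$ and $k=j-3n-m$. The interval $U$ contains at least $3^{j/4}$ non-overlapping intervals $I$ of length $3^{-k}$. Divide each of them into $3^n$ intervals $I_{k+n}(s)$, and take the sites of level $j$ centered at these points $s$.

Fix $I$ and a listed curve $\vartheta$ on $I$. Apply Lemma \ref{L2}, with the present $m$, to $\vartheta$ on each of the $3^n$ subintervals. By successive conditioning, all $3^n$ events fail with probability at most $2^{-3^n}$. Since $3^j\e^{Ck^2}2^{-3^n}\le\e^{-j^2}$, we may assume that at least one of these events occurs for every pair $(I,\vartheta)$.

Given a minimizer $\gg$ and an interval $I$, choose a listed $\vartheta$ with $\|\gg-\vartheta\|_I\le k^{3\nu}$, and a subinterval $I_{k+n}(s)$ whose event occurs. On it, $\|\gg-\vartheta\|_{I_{k+n}(s)}\le3^{\zeta n}k^{3\nu}\le2^m$. So $\gg$ is $m^{3\nu}$-regular on $I_l(s)$ for $j-2n\le l\le j-2n+m$. As $m\ge3n$ and $Cm^{3\nu}\le\LL_j$, each $I$ contains a site as in (2).
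\end{proof}

\section{Coalescence of minimizers and proof of Theorem \ref{T3}}

\subsection{Wells along a minimizer}

Let $I$ be an interval and $\vv=\vv_I$. With $\mathbf e_i$ the coordinate vectors, put
$$\mathscr Df(x)=\sum_{i=1}^d\{f(x+\vv\mathbf e_i)+f(x-\vv\mathbf e_i)-2f(x)\},\qquad\omega_k=2\sum_{i=1}^d(1-\cos\vv k_i),$$
and $\sigma_I^2=|I|\sum_kq_k^2\omega_k^2$. For a path $\eta$ define
$$\xi_{I,\eta}(W)=\frac1{\sigma_I}\int_I(\mathscr DW)(\d t,\eta_t),\qquad
\Phi_{I,\eta}(t,x)=\frac1{\sigma_I}\int_{I\cap[0,t]}(\mathscr DR)(x-\eta_r)\,\d r.$$
For deterministic $\eta$, the variable $\xi_{I,\eta}$ is standard Gaussian and $\Phi_{I,\eta}=\E[\xi_{I,\eta}W]$ is the corresponding unit vector of $\CM$. Non-overlapping intervals give orthogonal vectors. For any path $\eta'$, adding $\ll\Phi_{I,\eta}$ to $W$ increases $S(\eta')-S(\eta)$ by $\ll\int_I\phi_I(\eta'_t-\eta_t)\,\d t$, where
$$\phi_I(y)=\frac1{\sigma_I}\sum_kq_k^2\omega_k(1-\cos k\cdot y)\ge0.$$
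So for $\ll\ge0$ this operation digs a well along $\eta$. If $\eta$ is a minimizer, or the unique minimizer, then it remains so.

We have $\sigma_I\asymp\En_I$ and
\begin{equation}\label{well}
c\,\frac{\En_I}{|I|}\Big(1\wedge\frac{|y|^2}{\vv^2}\Big)\le\phi_I(y)\le C\,\frac{\En_I}{|I|}\,\frac{|y|^2}{\vv^2},\qquad y\in\T^d.
\end{equation}
For the upper bounds, use $\omega_k\le C(1\wedge\vv^2|k|^2)$. Since $0<\aa<1$, this gives $\sum q_k^2\omega_k^2\le C\vv^{2+2\aa}$ and $\sum q_k^2\omega_k|k|^2\le C\vv^{2\aa}$. For the lower bounds, keep only $k\in[N,2N]^d$ with $N=\lceil1/\vv\rceil$. On this box $\omega_k\ge c$, and summing the geometric series shows that the average of $1-\cos k\cdot y$ is at least $c(1\wedge N^2|y|^2)$.

Taking $Z=\pm\vv\mathbf e_i$ in \eqref{reg} and adding, we also get
\begin{equation}\label{bias}
|\xi_{I,\eta}(W)|\le C\LL\qquad\text{if $\eta$ is $\LL$-regular on $I$ for $W$.}
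\end{equation}

Until the end of \S4.2, $\gg=\gg(W)$ is the a.s.\ unique minimizer on $[0,T]$ between two fixed points. The next lemma is a one-sided Cameron--Martin formula for the anticipating shifts $\Phi_{I,\gg}$.

\begin{lem}\label{L4}
Let $\mathscr I$ be a finite family of non-overlapping intervals in $[0,T]$, and let $\ll\ge0$. For every measurable $\varphi\ge0$ on $\Omega$,
$$\E\Big[\varphi\Big(W+\ll\sum_{I\in\mathscr I}\Phi_{I,\gg}\Big)\prod_{I\in\mathscr I}\e^{-\ll\xi_{I,\gg}(W)-\ll^2/2}\Big]\le\E\varphi(W).$$
\end{lem}

\begin{proof}
Let $(\eta^l)$ be a dense sequence of paths with the given endpoints. Let $\gg^N$ be the first path of least action among $\eta^1,\dots,\eta^N$. The deterministic shift by $\ll\sum_I\Phi_{I,\eta^l}$ maps $\{\gg^N=\eta^l\}$ into itself. By the Cameron--Martin theorem,
$$\E\Big[\varphi\Big(W+\ll\sum_I\Phi_{I,\eta^l}\Big)\prod_I\e^{-\ll\xi_{I,\eta^l}-\ll^2/2};\ \gg^N=\eta^l\Big]\le\E[\varphi;\ \gg^N=\eta^l].$$
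Summing over $l$ gives the inequality with $\gg^N$ in place of $\gg$. By (a), $\gg^N\to\gg$ weakly, so $\Phi_{I,\gg^N}\to\Phi_{I,\gg}$ in $\Omega$ and $\xi_{I,\gg^N}\to\xi_{I,\gg}$. Fatou's lemma proves the assertion for bounded continuous $\varphi\ge0$. This is an inequality between two finite measures on a Polish space, so it holds for all $\varphi\ge0$.
\end{proof}

\subsection{Attraction}

Let $\gg'$ be a second path. A \emph{link of cost $g$} on $[a,b]$ is a pair of paths, $\eta$ from $\gg_a$ to $\gg'_b$ and $\eta'$ from $\gg'_a$ to $\gg_b$, such that
$$S^W_{[a,b]}(\eta)+S^W_{[a,b]}(\eta')\le S^W_{[a,b]}(\gg)+S^W_{[a,b]}(\gg')+g.$$
We measure the distance between $\gg$ and $\gg'$ on $I$ by
$$\Delta_I=\frac1{|I|}\int_I\Big(1\wedge\frac{|\gg_t-\gg'_t|^2}{\vv_I^2}\Big)\d t.$$

\begin{lem}\label{L5}
\begin{enumerate}
\item[$(1)$] Let $\gg'$ be a minimizer on $J\supset I$ for $W$, and let $\gg$ be a minimizer on $J$ for $W-\ll\Phi_{I,\gg}$, where $\ll>0$. If $J$ contains a link of cost $g$ on each side of $I$, then $\Delta_I\le Cg/(\ll\En_I)$.
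\item[$(2)$] Let $N\in\N$ and $0\le\ll\le N^2$. Suppose that $\gg,\gg'$ have length at most $1$ on $I$, that $\gg$ is $\LL$-regular on $I$ for $W-\ll\Phi_{I,\gg}$, and that $\Delta_I\le\frac1{4N}$. Then $I$ contains a link of cost $(3\LL+C)\En_I$, and a time at which $|\gg-\gg'|\le\vv_I$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use the two links to exchange the middle parts of $\gg$ and $\gg'$. This gives paths $\eta,\eta'$ on $J$, with the endpoints of $\gg,\gg'$ respectively, such that $\eta=\gg'$ on $I$ and $S(\eta)+S(\eta')\le S(\gg)+S(\gg')+2g$. The two minimality assumptions give $S(\eta')\ge S(\gg')$ and $S(\eta)\ge S(\gg)+\ll\int_I\phi_I(\gg'-\gg)$. Now apply \eqref{well}.

(2) Divide $I$ into $N$ equal parts. On one of them the integrand of $\Delta_I$ has average at most $\frac1{4N}$. In the first and last thirds of that part there are times $a$ and $b$ at which $|\gg-\gg'|^2\le\vv_I^2/N$. Note that $\frac{|I|}{3N}\le b-a\le\frac{|I|}N$. Lift $Z=\gg'-\gg$ so that $|Z_a|^2\le\vv_I^2/N$. Then $|Z|\le3<\pi$ on $[a,b]$, and so $|Z_b|^2\le\vv_I^2/N$ too. Take
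$$\eta_t=\gg_t+\frac{t-a}{b-a}Z_b,\qquad\eta'_t=\gg_t+\frac{b-t}{b-a}Z_a.$$
For the noise $W-\ll\Phi_{I,\gg}$, apply the upper bound in \eqref{reg} to $\eta,\eta'$ and the lower bound to $\gg'$. The terms with $p$ cancel, so for this noise the cost is at most $(3\LL+6C_*)\En_I$. By \eqref{well}, restoring the well adds at most $C\ll(b-a)\En_I/(|I|N)\le C\En_I$.
\end{proof}

Let $\rho_j=3^{-4\zeta j}$. A \emph{block of level $j$} is an interval $J\subset[T/8,7T/8]$ of length $3^{-j/3}$. For an interval $J'$ with $J\subset J'\subset[0,T]$, we say that $\gg$ \emph{attracts in $(J,J')$} if the following holds. Whenever a minimizer $\gg'$ on $[0,T]$ is within $\rho_j$ of $\gg$ at two times $a,b\in J'$ with $[a,b]\supset J$, it coincides with $\gg$ on the middle third of $J$.

\begin{prp}\label{P1}
Let $j$ be large.
\begin{enumerate}
\item[$(1)$] For a block $J$ of level $j$, the probability that $\gg$ does not attract in $(J,[0,T])$ is at most $2\e^{-j^\kappa}$.
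\item[$(2)$] For $j^2$ disjoint blocks $J$ of level $j$, the probability that $\gg$ attracts in none of the pairs $(J,J)$ is at most $\e^{-cj^2}$.
\end{enumerate}
\end{prp}

\begin{proof}
Fix $(J,J')$. Starting at $\min J+\rho_j$, place consecutive intervals $U_j^-,U_{j+1}^-,\dots$ from left to right, with $|U_i^-|=3^{-i/2}$. Place $U_j^+,U_{j+1}^+,\dots$ symmetrically, from right to left. They lie in the outer thirds of $J$.

\medskip\noindent\emph{Step 1: gates.} Let $U=U_i^\pm$, $n=n_i$ and $N=\lceil i^{1/5}\rceil$. Let $V_1,V_2,\dots$ be the sites of level $i$ in $U$ given by Lemma \ref{L3}. Let $G_U$ be the event that $\gg$ has properties (1) and (2) of that lemma. Put $\Psi_l=N^2\sum_I\Phi_{I,\gg}$, where $I$ runs over the windows of $V_l$, and define
\begin{align*}
E_l&=\{\text{for $W$, $\gg$ is $\LL_i$-regular on all windows of $V_l$}\},\\
B_l&=\{\text{for $W-\Psi_l$, $\gg$ is a minimizer on $V_l$ and is $\LL_i$-regular on all its windows}\},\\
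B_l^*&=B_l\setminus\textstyle\bigcup_{l'<l}B_{l'}.
\end{align*}
The events $E_l,B_l$ depend only on $\gg$ and on the increments of $W$ in $V_l$. Call $V_l$ a \emph{gate} if $B_l$ holds and, for each flank $I$ of $V_l$, $\gg$ is a minimizer on $J'$ for $W-3^{-n}\Phi_{I,\gg}$.

Let $\varphi\ge0$ be any function of $\gg$ and of the increments of $W$ outside $J$. We claim that
\begin{equation}\label{gate}
\E[\varphi;\ G_U,\ U\text{ contains no gate}]\le Ci^{3\nu}3^{-n}\,\E\varphi.
\end{equation}

The map $W\mapsto W+\Psi_l$ sends $E_l$ into $B_l$. It does not change $\gg$, $\varphi$, or the events $B_{l'}$ with $l'\ne l$. On $E_l$, by \eqref{bias}, the weight in Lemma \ref{L4} is at least
$$\exp[-Cn(N^2\LL_i+N^4)]\ge\exp[-Ci^{9/10}].$$
Applying that lemma to $\varphi1_{B_l^*}$, we get
$$\E\Big[\varphi;\ E_l\setminus\bigcup_{l'<l}B_{l'}\Big]\le\e^{Ci^{9/10}}\E[\varphi;B_l^*].$$
The events $B_l^*$ are disjoint, and on $G_U$ at least $3^{i/4}$ of the $E_l$ occur. Summing over $l$ gives
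\begin{equation}\label{g1}
\E\Big[\varphi;\ G_U\setminus\bigcup_lB_l\Big]\le3^{-i/4}\e^{Ci^{9/10}}\E\varphi\le3^{-n}\E\varphi.
\end{equation}

Next, let $I$ be a flank of $V_l$ and write $\Phi=\Phi_{I,\gg}$. On $G_U$ we have $|\xi_{I,\gg}|\le u:=Ci^{3\nu}$. For an integer $q\ge0$, let $O_q$ be the event that $\gg$ is a minimizer on $J'$ for $W-q3^{-n}\Phi$ but not for $W-(q+1)3^{-n}\Phi$. These events are disjoint, because wells preserve minimality. The flank $I$ violates the gate condition exactly on $O_0$. The map $W\mapsto W+q3^{-n}\Phi$ sends $B_l^*\cap O_0$ into $B_l^*\cap O_q$. If $|\xi_{I,\gg}|\le u$ and $q\le3^n/u$, its weight in Lemma \ref{L4} is at least $\e^{-2}$. Summing over these $q$, we obtain
$$\E[\varphi;\ G_U\cap B_l^*\cap O_0]\le\e^2u3^{-n}\,\E[\varphi;B_l^*].$$
We sum this over $l$ and both flanks and add \eqref{g1}. This proves \eqref{gate}.

\medskip\noindent\emph{Step 2: passing through the gates.} Suppose that $K\le2^{j/4}$ and that every $U_i^\pm$, $i\ge j$, contains a gate. We show that $\gg$ attracts in $(J,J')$. Let $\gg',a,b$ be as in the definition. By (a), both paths have length at most $1$ on each $U_i^\pm$. We prove by induction on $i\ge j$ that
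\begin{equation}\label{ind}
J'\text{ contains links of cost }\En_i\text{ to the left of }U_i^-\text{ and to the right of }U_i^+.
\end{equation}
For $i=j$, (b) gives links on $[a,a+\rho_j]$ and $[b-\rho_j,b]$ of cost $CK^2\sqrt{\rho_j}\le\En_j$.

Assume \eqref{ind} for $i$. Let $V$, with center $s$, be a gate in $U_i^-$ or $U_i^+$, and let $n,N$ be as in Step 1. Since $2\zeta-1>2$, Lemma \ref{L5}(1) on $J'$ gives, for each flank $I$ of $V$,
$$\Delta_I\le C3^n\En_i/\En_{i-n}\le C3^{-n}\le\tfrac14.$$
By Lemma \ref{L5}(2) with parameters $\ll=0$ and $1$ in place of $N$, each flank on which $\gg$ is $i^{3\nu}$-regular contains a link of cost $(3i^{3\nu}+C)\En_{i-n}\le\En_{i-2n}$. We therefore add to the hypotheses of this step that all the events $G_{U_i^\pm}$ hold. Then the statement
\begin{equation}\label{fun}
V\text{ contains a link of cost }4\LL_i\En_k\text{ on each side of }I_k(s)
\end{equation}
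is true for $k=i-2n$.

Suppose that \eqref{fun} holds for some $k\le i+n$, and let $I$ be an outer third of $I_k(s)$. Start from the event $B_l$ of the gate and restore the wells in the other windows. We see that for $W-N^2\Phi_{I,\gg}$, the path $\gg$ is a minimizer on $V$ and is $\LL_i$-regular on $I$. Lemma \ref{L5}(1) on $V$ gives
$$\Delta_I\le C\LL_i/N^2\le\tfrac1{4N}.$$
By Lemma \ref{L5}(2), $I$ contains a link of cost $(3\LL_i+C)\En_{k+1}\le4\LL_i\En_{k+1}$. This is \eqref{fun} for $k+1$. At $k=i+n+1$ the cost is at most $\En_{i+1}$. So \eqref{ind} holds for $i+1$.

Along the way, Lemma \ref{L5}(2) has produced times in $U_i^-$ and in $U_i^+$ at which $|\gg-\gg'|$ tends to $0$ as $i\to\infty$. So the two paths meet in each outer third of $J$. By the uniqueness of $\gg$, they coincide between these meeting times.

\medskip\noindent\emph{Step 3: conclusion.} Let $O(J,J')$ be the event that, for some $U=U_i^\pm$, $G_U$ holds but $U$ contains no gate. By \eqref{gate},
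$$\E[\varphi;O(J,J')]\le C\sum_{i\ge j}i^{3\nu}3^{-i^\kappa}\,\E\varphi\le\e^{-j^\kappa}\E\varphi.$$
By Lemma \ref{L3} and (a), the probability that $K>2^{j/4}$ or that some $G_U$ fails is at most $\e^{-cj^2}$. Taking $\varphi=1$ and using Step 2 proves (1). The event $O(J,J)$ depends only on $\gg$ and on the increments of $W$ in $J$. So we may take for $\varphi$ the product of the indicators of these events for other blocks. By induction, all $j^2$ of them occur with probability at most $\e^{-j^{2+\kappa}}$. This proves (2).
\end{proof}

\subsection{From fixed endpoints to all endpoints}

Proposition \ref{P1} concerns one minimizer with fixed endpoints. The next lemma rules out exceptional endpoints.

\begin{lem}\label{L6}
For each $r\in\N$ there is $\ell(r)>0$ with the following property. Let $0<\rho\le cT$, let $t_1,\dots,t_r\in[0,7T/8]$, and let $\mathscr N\subset\T^d$ be finite and $\rho^{\ell(r)}$-dense. Outside an event of probability at most $\rho$, for every minimizer $\gg'$ on $[0,T]$ there is a minimizer $\gg$ with endpoints in $\mathscr N$ such that $\max_i|\gg_{t_i}-\gg'_{t_i}|\le\rho$.
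\end{lem}

\begin{proof}
Let $z_1,\dots,z_r$ range over a $\rho/8$-dense set of at most $C\rho^{-d}$ points. Let $E_z$ be the event that the following three conditions hold: $K\le\frac1{8\rho}$; some minimizer $\gg'$ satisfies $\max_i|\gg'_{t_i}-z_i|\le\rho/8$; no minimizer $\gg$ with endpoints in $\mathscr N$ satisfies $\max_i|\gg_{t_i}-z_i|\le5\rho/8$. Since $\P(K>\frac1{8\rho})\le\rho/2$, it suffices to show that $\sum_z\P(E_z)\le\rho/2$.

Take a smooth cut-off $0\le\chi\le1$ at scale $\rho$, with $\chi(x)=0$ for $|x|\le\rho/4$ and $\chi(x)=1$ for $|x|\ge\rho/2$. Let $F\in\CM$ have time derivative
$$f_t(x)=\rho^{-4}\sum_i1_{[t_i,t_i+\rho^4]}(t)\,\chi(x-z_i).$$
Then $\|F\|_\CM\le r\rho^{-C}$. Suppose that both $W$ and $W+\ll F$ belong to $E_z$, with $\ll>0$. For both noises, a minimizer moves by at most $\rho/8$ in time $\rho^4$. Let $\gg'$ be the minimizer provided by $W\in E_z$, let $x',y'$ be its endpoints, and let $x,y$ be nearest points of $\mathscr N$. Then $\int f_t(\gg'_t)\,\d t=0$, while a minimizer $\gg$ from $x$ to $y$ for $W+\ll F$ has $\int f_t(\gg_t)\,\d t\ge1$. Hence
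$$A^{W+\ll F}(x',y')\le A^W(x',y'),\qquad A^{W+\ll F}(x,y)\ge A^W(x,y)+\ll.$$
By \eqref{Hol}, $\ll\le C\rho^{\ell(r)/2-2}$. So (d) gives $\P(E_z)\le r\rho^{\ell(r)/2-C}$, and it remains to take $\ell(r)$ large.
\end{proof}

Let $\mathscr N_j=(2\pi3^{-Lj}\Z)^d/(2\pi\Z)^d$, where, in this formula only, $L$ denotes a fixed integer so large that $\mathscr N_{j-1}$ is $\rho_j^{\ell(4)}$-dense for $j\ge2$. These sets increase with $j$, and $\#\mathscr N_j\le\e^{Cj}$. Let $\mathscr M_j$ be the set of minimizers on $[0,T]$ with endpoints in $\mathscr N_j$. By (c), a.s.\ it has one element for each pair of endpoints.

\begin{prp}\label{P2}
For large $j$, outside an event of probability at most $3^{-j}$, every minimizer on $[0,T]$ coincides on $[T/4,3T/4]$ with an element of $\mathscr M_j$.
\end{prp}

\begin{proof}
For $i>j$, fix $i^2$ disjoint blocks of level $i$ in $[T/8,T/4]$, and another $i^2$ in $[3T/4,7T/8]$. By Proposition \ref{P1}(2) and Lemma \ref{L6}, the following two statements hold outside an event of probability at most $\e^{Ci-ci^2}+i^4\rho_i\le3^{-i}$.
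\begin{itemize}
\item Each $\gg\in\mathscr M_i$ attracts in $(J^-,J^-)$ and in $(J^+,J^+)$ for some left block $J^-$ and some right block $J^+$.
\item For each left block and each right block, the conclusion of Lemma \ref{L6} holds for their four endpoints, with $\rho=\rho_i$ and $\mathscr N=\mathscr N_{i-1}$.
\end{itemize}
Given $\gg\in\mathscr M_i$, there is then $\gg'\in\mathscr M_{i-1}$ within $\rho_i$ of $\gg$ at the endpoints of $J^-$ and $J^+$. It meets $\gg$ in both blocks. By uniqueness, $\gg'=\gg$ on $[T/4,3T/4]$. Therefore, outside an event of probability $\sum_{i>j}3^{-i}\le3^{-j}$, the families $\bigcup_i\mathscr M_i$ and $\mathscr M_j$ have the same restrictions to $[T/4,3T/4]$.

By Lemma \ref{L6} and the Borel--Cantelli lemma, a.s.\ every minimizer $\gg'$ can be approximated arbitrarily well, at any finite set of rational times in $[T/4,3T/4]$, by elements of $\bigcup_i\mathscr M_i$. On the above event these have finitely many restrictions. So $\gg'$ agrees exactly at those times with an element of $\mathscr M_j$. As the set of times increases to all rationals, one element is used infinitely often. It equals $\gg'$ on $[T/4,3T/4]$.
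\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $j\to\infty$ in Proposition \ref{P2} and use the stationarity of the increments of $W$. Almost surely, for every rational interval of length at most $1$, the minimizers on it have finitely many restrictions to its middle half. The interval $[a,b]$ is covered by the middle halves of finitely many such intervals inside $[s,t]$. This proves the first assertion. For the second, let $z_i$ be the positions at time $t/2$ of the minimizers on $[0,t]$, and let $g_i(y)$ be the minimal action from $(t/2,z_i)$ to $(t,y)$.
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

We write $\Gamma_T=\exp[C(\log\frac2T)^{1/\kappa}]$, where $C$ may increase from line to line.

\begin{proof}[Proof of Theorem \ref{T1}]
The main point is to prove, for $T\in(0,1]$ and bounded Lipschitz $f$ on $\B$, that
\begin{equation}\label{ASF}
\Lip(P_Tf)\le\Gamma_T\|f\|_\infty+\tfrac12\Lip(f).
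\end{equation}

\medskip\noindent\emph{Step 1: a time at which the minimizers are separated.} Take a large $j_0=\lceil C\log\frac2T\rceil$ with $3^{-j_0}\le10^{-3}$. Put $\mathscr N=\mathscr N_{j_0}$ and $N_0=(\#\mathscr N)^2\le(2/T)^C$. Let $\gg,\gg'$ be the minimizers for two fixed pairs of endpoints in $\mathscr N$, and let $j\ge j_0$.

Suppose that $0<|\gg_s-\gg'_s|\le\rho_j$ for some $s\in[T/4,T/2]$. Then either $s$ is within $3^{-j/3}$ of the first or last time at which $|\gg-\gg'|\le\rho_j$, or $\gg$ does not attract in $(J,[0,T])$ for the block $J$ of level $j$ centered at $s$. By Proposition \ref{P1}(1),
$$\int_{T/4}^{T/2}\P(0<|\gg_s-\gg'_s|\le\rho_j)\,\d s\le2\cdot3^{-j/3}+T\e^{-j^\kappa}.$$
Take $j=\lceil C(\log\frac2T)^{1/\kappa}\rceil$ and sum over the $N_0^2$ pairs. We find a deterministic $s\in[T/4,T/2]$ such that, with probability at least $1-2\cdot10^{-3}$, the set
$$\Sigma(W)=\{\gg_s:\ \gg\text{ is a minimizer on }[0,T]\}$$
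equals $\{\gg_s:\gg\in\mathscr M_{j_0}\}$ and its distinct points are more than $\rho:=\rho_j\ge\Gamma_T^{-1}$ apart.

\medskip\noindent\emph{Step 2: a good event.} Partition $\T^d$ into equal cubes $Q_i$ with diameter between $c\rho$ and $\rho$. Let $r=c\rho/N_0$, and let $Q_i^{(l)}$ be the set of points of $Q_i$ at distance at least $lr$ from $\partial Q_i$. The law of $\Sigma$ is translation invariant. Hence, if the constant in $r$ is small,
$$\P\Big(\#\Sigma\le N_0,\ \Sigma\not\subset\bigcup_iQ_i^{(3)}\Big)\le CN_0r/\rho\le10^{-3}.$$
Take $K_0=CT^{-1/2}$ with $\P(K>K_0)\le10^{-3}$, and put $\tau=(r/K_0)^2\wedge(T/4)$. Say that a path is of \emph{class $i$} if it stays in $Q_i^{(2)}$ during $[s,s+\tau]$. Choose smooth cut-offs $0\le\chi_i\le1$, supported inside $Q_i$ and equal to $1$ on $Q_i^{(2)}$. Let $F_i\in\CM$ have time derivative $\tau^{-1}1_{[s,s+\tau]}\chi_i$. The number of cubes and the norms $\|F_i\|_\CM$ are at most $\Gamma_T$. Adding $\sum_i\theta_iF_i$ to the noise adds exactly $\theta_i$ to the action of each path of class $i$.

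Let $A_i(x,y)$ be the infimum of the action on $[0,T]$ over the paths of class $i$ from $x$ to $y$. By (d), $\P(|A_i(x,y)-A_{i'}(x,y)|\le2\delta_0)\le4\delta_0\|F_i\|_\CM$ for $i\ne i'$. So we can choose $\delta_0\ge\Gamma_T^{-1}$ such that the event $E$ defined by the following conditions has probability at least $0.99$.
\begin{itemize}
\item $K\le K_0$, and each point of $\Sigma$ is the position at time $s$ of a minimizer with endpoints in $\mathscr N$.
\item $\Sigma\subset\bigcup_iQ_i^{(3)}$, and each cube contains at most one point of $\Sigma$.
\item $|A_i(x,y)-A_{i'}(x,y)|>2\delta_0$ for all $x,y\in\mathscr N$ and $i\ne i'$.
\end{itemize}
On $E$, a minimizer on $[0,T]$ with $\gg_s\in Q_i$ is of class $i$. We claim that
\begin{equation}\label{stab}
\bar W\in E,\quad W=\bar W+\sum_i\theta_iF_i\in E,\quad\max_i|\theta_i|\le\delta_0\quad\Longrightarrow\quad\Sigma(W)\subset\Sigma(\bar W).
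\end{equation}
Indeed, let $\gg$ be a minimizer for $W$ with endpoints $x,y\in\mathscr N$, and let $i$ be its class. Write $\bar A_{i'}$ for $A_{i'}(x,y)$ computed with $\bar W$. Then $S^{\bar W}(\gg)=\bar A_i$, and $\bar A_i+\theta_i\le\bar A_{i'}+\theta_{i'}$ for all $i'$. By the third condition, $\bar A_i=\min_{i'}\bar A_{i'}$. Since each minimizer for $\bar W$ belongs to some class, $\gg$ is a minimizer for $\bar W$. This proves \eqref{stab}.

\medskip\noindent\emph{Step 3: the coupling.} Let $\theta_i$ be independent $N(0,\varsigma^2)$ variables, where $\varsigma^2\sum_i\|F_i\|_\CM^2\le\frac12$. Let $\bar W$ be an independent Gaussian field, obtained from a copy of the noise by changing the covariance of its projection on $\operatorname{span}\{F_i\}\subset\CM$ from $I$ to $I-\varsigma^2\sum_iF_i\otimes F_i$. Then
$$W:=\bar W+\sum_i\theta_iF_i$$
has the law of the noise. By Pinsker's inequality, the laws of $W$ and $\bar W$ differ by at most $C\varsigma^2\sum_i\|F_i\|_\CM^2$ in total variation. So we can choose $\varsigma\ge\Gamma_T^{-1}$ such that
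$$\P(\bar W\notin E)\le0.02,\qquad\P\big(\max_i|\theta_i|>\delta_0/2\big)\le0.01.$$

Let $\delta=\|h-h'\|\le\delta_0/2$, and choose representatives with $0\le h-h'\le\delta$. If $\bar W\in E$ and $\Sigma(\bar W)\cap Q_i=\{z_i\}$, put
$$w_i=X^{\bar W}_s(h)(z_i)-X^{\bar W}_s(h')(z_i)\in[0,\delta].$$
Otherwise put $w_i=0$. Define $W'=W+\sum_iw_iF_i$. Given $\bar W$, this is a deterministic shift of the Gaussian vector $(\theta_i)$. Hence the laws of $W'$ and $W$ differ by at most $\Gamma_T\delta$ in total variation. Since $0\le\sum_iw_i\chi_i\le\delta$, we always have
$$\|X_T^W(h)-X_T^{W'}(h')\|\le2\delta.$$

With probability at least $0.95-\Gamma_T\delta$, all three of $\bar W,W,W'$ lie in $E$ and $\max_i|\theta_i|\le\delta_0/2$. We show that then $X_T^W(h)=X_T^{W'}(h')$. The three noises agree up to time $s$. An optimal path $\gg$ for $X_T^W(h)(y)$ is a minimizer on $[0,T]$. By \eqref{stab}, $\gg_s=z_i$ for some $i$, and $\gg$ is of class $i$. Therefore
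$$X_T^W(h)(y)=X_s(h)(z_i)+S^W_{[s,T]}(\gg)=X_s(h')(z_i)+S^{W'}_{[s,T]}(\gg)\ge X_T^{W'}(h')(y).$$
The reverse inequality follows in the same way from \eqref{stab} for $W'$. We conclude that
$$|P_Tf(h)-P_Tf(h')|\le\Gamma_T\delta\|f\|_\infty+2\delta(0.05+\Gamma_T\delta)\Lip(f).$$
Dividing any segment of $\B$ into short pieces gives \eqref{ASF}.

\medskip\noindent\emph{Step 4: iteration.} Let $t\le1$ and $T_k=t/(2k^2)$, so that $\sum_kT_k<t$. The semigroup increases neither $\|f\|_\infty$ nor $\Lip(f)$. Applying \eqref{ASF} with $T=T_1,\dots,T_n$ gives
$$\Lip(P_tf)\le\sum_{k=1}^n2^{1-k}\Gamma_{T_k}\|f\|_\infty+2^{-n}\Lip(f).$$
Since $\Gamma_{T_k}\le\Gamma_t\exp[C(\log2k)^{1/\kappa}]$, letting $n\to\infty$ yields $\Lip(P_tf)\le\Gamma_t\|f\|_\infty$. Bounded Lipschitz functions determine the total variation norm, so this holds for all $f\in\mathscr B_b(\B)$. The case $t>1$ follows from the semigroup property.
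\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $E_1$ be the event that all minimizers on $[0,3]$ have the same position at time $3/2$. We first show that $\P(E_1)>0$.

By (a)--(c), minimizers on $[1,2]$ whose endpoints tend to $0$ converge uniformly to the unique minimizer from $0$ to $0$. By Theorem \ref{T3}, their positions at time $3/2$ lie in a finite set. So there are constants $\rho\in(0,1)$ and $M$ such that the following event $E_0$ has positive probability: $\sup_{t\le3}\|W_t\|_{C^1}\le M$, and all minimizers on $[1,2]$ with $|\gg_1|,|\gg_2|\le\rho$ have the same position at time $3/2$.

Take a smooth $0\le\chi\le1$ with $\chi(0)=0$ and $\chi(x)=1$ for $|x|\ge\rho/2$. Let $F\in\CM$ have time derivative $1_{[0,1]\cup[2,3]}\chi$, and consider the noise $W+uF$ with $W\in E_0$ and $u$ large. On any subinterval of $[0,1]$,
$$c\int|\dot\gg|^2-C_M\le S(\gg)-u\int\chi(\gg)\le C\int|\dot\gg|^2+C_M.$$
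The minimal actions on $[1,2]$ are bounded in absolute value by $C_M$.

Let $\gg$ be a minimizer on $[0,3]$, and suppose that $|\gg_1|>\rho$. On $[0,1]$, compare it with a piecewise linear path which rests at $0$ during $[u^{-1/2},1-u^{-1/2}]$. This gives $\int_0^1\chi(\gg)\le C_Mu^{-1/2}$. Hence there is a last time $a<1$ with $|\gg_a|\le\rho/2$, and $1-a\le C_Mu^{-1/2}$. On $[a,2]$, compare $\gg$ with the path which rests at $\gg_a$ until time $1$ and then follows a minimizer to $\gg_2$. This gives $c\rho^2/(1-a)\le C_M$, which is false for large $u$. So $|\gg_1|\le\rho$, and similarly $|\gg_2|\le\rho$. Thus $E_0+uF\subset E_1$, and $\P(E_1)>0$ by the Cameron--Martin theorem.

On $E_1$, let $z$ be the common position. Then $X_3(h)(y)$ is the constant $X_{3/2}(h)(z)$ plus the minimal action from $(3/2,z)$ to $(3,y)$. So $X_3(h)\in\B$ does not depend on $h$. The analogous events on the intervals $[3k,3k+3]$ are independent and have the same probability. Let $\tau_*$ be the right end of the first interval whose event occurs. This proves (1).

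By (1), $\|\mu_1P_t-\mu_2P_t\|_{var}\le2\P(\tau_*>t)$ for all probability measures $\mu_1,\mu_2$ on $\B$. Hence $P_t(h,\cdot)$ is Cauchy in total variation as $t\to\infty$. Its limit is the unique invariant probability measure, and (2) follows.
\end{proof}

\section{Proof of Theorem \ref{T4}}

Let $\aa>1$. Then $W\in C([0,\infty);C^2(\T^d))$, and $\sum_kq_k^2|k|^{4+2\delta}<\infty$ for some $\delta>0$. Consider the characteristic system
\begin{equation}\label{char}
\d\gg_t=\nn H(p_t)\,\d t,\qquad\d p_t=\nn W(\d t,\gg_t).
\end{equation}
Its drift and its $\ell^2$-valued diffusion coefficient have bounded, H\"older continuous first derivatives. By \cite[Theorem 4.6.5]{Kun}, it generates a stochastic flow $\Xi_t$ of $C^1$-diffeomorphisms of $\T^d\times\R^d$, whose derivatives are jointly continuous.

\begin{lem}\label{L7}
Fix $t>0$. Almost surely, any two points are joined by a minimizer on $[0,t]$ which is the first component of a trajectory $(\gg,p)$ of $\Xi$. For such a minimizer and any smooth $Z$,
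\begin{equation}\label{var}
\frac{\d}{\d u}S_{[0,t]}(\gg+uZ)\Big|_{u=0}=p_t\cdot Z_t-p_0\cdot Z_0.
\end{equation}
\end{lem}

\begin{proof}
Let $W^N$ be spatial mollifications of $W$, so that $W^N\to W$ in $C([0,t];C^2)$. By the standard moment estimates for Lipschitz SDEs and Kolmogorov's criterion, the corresponding flows converge to $\Xi$ locally uniformly in probability. We pass to a subsequence along which they converge a.s.

In the variables $\gg$ and $p-\nn W^N_r(\gg)$, the system \eqref{char} for $W^N$ is an ODE with locally Lipschitz coefficients. It is the Euler--Lagrange equation of the action. So all minimizers for $W^N$ are trajectories. Their energies are bounded uniformly in $N$, and the second variable has derivative $-\nn^2W^N_r(\gg_r)\dot\gg_r$. Hence their initial momenta are bounded. For given endpoints, a subsequence converges in $C^1$ to a trajectory of $\Xi$, and this limit is a minimizer for $W$. Formula \eqref{var} is the usual first variation at a minimizer, with $p=\nn L(\dot\gg)$.
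\end{proof}

Distinct trajectories have distinct restrictions to every time interval. So Theorem \ref{T3} fails for $\aa>1$.

\begin{proof}[Proof of Theorem \ref{T4}]
Let $(x_n)$ be dense in $\T^d$, and put $g(x)=\sum_n2^{-n}|x-x_n|^2$. This function is Lipschitz and semiconcave. A sum of semiconcave functions is differentiable only where each of them is. So $g$ is not differentiable at any of the points $x_n+(\pi,\dots,\pi)$, and these are dense. Let $\mathscr A\subset\B$ be the Borel set of functions which are $C^1$ on some ball. We show that a.s.\ $X_t(0)\in\mathscr A$ and $X_t(\delta g)\notin\mathscr A$.

(a) Let $Y(x)$ be the position at time $t$ of the trajectory from $(x,0)$, and let $a(x)$ be its action on $[0,t]$. Both are $C^1$ in $x$. By Lemma \ref{L7}, an optimal path for $X_t(0)(y)$ can be chosen to be a trajectory, and then $p_0=0$ by \eqref{var}. So $Y$ is onto, and
$$X_t(0)(y)=\min\{a(x):Y(x)=y\}.$$
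By Sard's theorem $Y$ has a regular value. Near it, $Y$ has finitely many $C^1$ inverse branches, so $X_t(0)$ is the minimum of finitely many $C^1$ functions. It equals one of them on some ball. Hence $X_t(0)\in\mathscr A$.

(b) Suppose that $\psi=X_t(\delta g)$ is $C^1$ on an open ball $U$. For $y\in U$, take an optimal trajectory $(\gg,p)$ ending at $y$, and let $x(y)=\gg_0$. Varying the final point and using \eqref{var}, we get $p_t=\nn\psi(y)$. So $x(y)$ is the first component of $\Xi_t^{-1}(y,\nn\psi(y))$, and it is continuous in $y$. Varying the initial point, we see that $\delta g$ is touched from below at $x(y)$ by a differentiable function with gradient $p_0$. Being semiconcave, $\delta g$ is differentiable at $x(y)$, with gradient $p_0$. Thus $y$ is the first component of $\Xi_t(x(y),\delta\nn g(x(y)))$, and the map $y\mapsto x(y)$ is injective. By invariance of domain its image is open. So $g$ is differentiable on a non-empty open set, which is a contradiction.
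\end{proof}

\section{Applications to specific models}

In this section $\mathscr L(u)$ is the law of a random distribution $u$, and $C_t$ is a constant multiple of the exponential factor in Theorem \ref{T1}. For $b\in\R^d$, the map $h\mapsto b+\nn h$ is a continuous injection of $\B$ into the distributions. It therefore preserves total variation distances, and the statements below follow directly from Section 2.

\subsection{Inviscid stochastic Burgers equations}

Consider
$$\d u+\tfrac12\nn|u|^2\,\d t=\nn\d W_t\quad\text{on }\T^d$$
for potential velocity fields $u$ with mean $b\in\R^d$. The variational solution is $u_t=b+\nn X_t$, where $X_t$ solves \eqref{HJ} with $H(p)=\frac12|b+p|^2$. This $H$ satisfies $(A1)$.

\paragraph{Example 7.1.} Let the force have the power law spectrum $|k|^2q_k^2=|k|^{-d-2\aa}$, $k\ne0$. The mode $k=0$ has no effect on $u$. Let $\aa\in(0,1)$ and $p>d$. By Morrey's inequality, two solutions with mean $b$ and initial values in $L^p$ satisfy
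$$\|\mathscr L(u_t)-\mathscr L(u'_t)\|_{var}\le C_t\|u_0-u'_0\|_{L^p},\qquad t>0.$$
All solutions with mean $b$ are equal after a random time with exponential tail, and their laws converge exponentially in total variation, uniformly in the initial value. For $\aa>1$ there are initial velocities, arbitrarily close in $L^\infty$, whose laws are mutually singular at all times.

\subsection{Stochastic scalar conservation laws}

Let $d=1$, let the flux $H$ satisfy $(A1)$, and consider
$$\d u+\partial_xH(u)\,\d t=\partial_x\d W_t\quad\text{on }\T^1.$$
For $u_0\in L^1$ with mean $b$, the variational solution is $u_t=b+\partial_xX_t$, where $X_t$ solves \eqref{HJ} with Hamiltonian $H(b+\cdot)$. It is the limit, in the sense of distributions, of the entropy solutions for mollified forcing.

\paragraph{Example 7.2.} Let the force have spectrum comparable to $|k|^{-\delta}$, so that $\aa=(\delta-1)/2$. It is trace class in $L^2$ exactly when $\delta>1$. Note that $\|h-h'\|\le\|\partial_xh-\partial_xh'\|_{L^1}$. Hence for $\delta\in(1,3)$ and initial values with the same mean,
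$$\|\mathscr L(u_t)-\mathscr L(u'_t)\|_{var}\le\big(C_t\|u_0-u'_0\|_{L^1}\big)\wedge\big(C\e^{-\ll t}\big),\qquad t>0.$$
For $\delta>3$, both bounds fail by Theorem \ref{T4}.

\begin{thebibliography}{99}

\bibitem{Bak} Y. Bakhtin, \emph{Hyperbolicity of one-sided minimizers for the noncompact Burgers equation with random kick forcing,} arXiv:2612.31322.

\bibitem{BCK} Y. Bakhtin, E. Cator, K. Khanin, \emph{Space-time stationary solutions for the Burgers equation,} J. Amer. Math. Soc. 27(2014), 193--238.

\bibitem{BGH} E. Bates, S. Ganguly, A. Hammond, \emph{Hausdorff dimensions for shared endpoints of disjoint geodesics in the directed landscape,} Electron. J. Probab. 27(2022).

\bibitem{BK} J. van den Berg, H. Kesten, \emph{Inequalities for the time constant in first-passage percolation,} Ann. Appl. Probab. 3(1993), 56--80.

\bibitem{Bor} A. Boritchev, \emph{Exponential convergence to the stationary measure for a class of 1D Lagrangian systems with random forcing,} arXiv:1601.01937.

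\bibitem{DV} A. Debussche, J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing,} Probab. Theory Related Fields 163(2015), 575--611.

\bibitem{DEP1} B. Dembin, D. Elboim, R. Peled, \emph{Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation,} arXiv:2204.02332.

\bibitem{DEP2} B. Dembin, D. Elboim, R. Peled, \emph{Minimal surfaces in strongly correlated random environments,} arXiv:2504.10379.

\bibitem{DS} N. Dirr, P.E. Souganidis, \emph{Large-time behavior for viscous and nonviscous Hamilton--Jacobi equations forced by additive noise,} SIAM J. Math. Anal. 37(2005), 777--796.

\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing,} Ann. of Math. 151(2000), 877--960.

\bibitem{GM} E. Gwynne, J. Miller, \emph{Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$,} Ann. Probab. 48(2020), 1861--1901.

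\bibitem{HM} M. Hairer, J.C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing,} Ann. of Math. 164(2006), 993--1032.

\bibitem{HM2} M. Hairer, J.C. Mattingly, \emph{The strong Feller property for singular stochastic PDEs,} arXiv:1610.03415.

\bibitem{IK} R. Iturriaga, K. Khanin, \emph{Burgers turbulence and random Lagrangian systems,} Comm. Math. Phys. 232(2003), 377--428.

\bibitem{IKZ} R. Iturriaga, K. Khanin, K. Zhang, \emph{Exponential convergence of solutions for random Hamilton--Jacobi equations,} arXiv:1703.10218.

\bibitem{Kun} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations,} Cambridge University Press, 1990.

\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur,} Comm. Partial Differential Equations 20(1995), 335--356.

\bibitem{W07} F.-Y. Wang, \emph{Harnack inequality and applications for stochastic generalized porous media equations,} Ann. Probab. 35(2007), 1333--1350.

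\bibitem{W15} F.-Y. Wang, \emph{Asymptotic couplings by reflection and applications for nonlinear monotone SPDEs,} Nonlinear Anal. 117(2015), 169--188.

\end{thebibliography}
\end{document}
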